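\documentclass[11pt]{amsart}
\usepackage{amssymb}

\title[Immersed CR structures]{The density of immersed Cauchy-Riemann structures on compact contact 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{subsection}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}
\newcommand\C{\mathbb{C}}
\newcommand\Z{\mathbb{Z}}
\newcommand\PP{\mathbb{P}}
\newcommand\cJ{\mathcal{J}}
\newcommand\cK{\mathcal{K}}
\newcommand\db{\bar{\partial}}
\newcommand\e{\epsilon}
\newcommand\Id{\mathrm{Id}}
\newcommand\Ein{\operatorname{Ein}}
\newcommand\Res{\operatorname{Res}}
\newcommand\dist{\operatorname{dist}}
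\newcommand\supp{\operatorname{supp}}
\newcommand\norm[1]{\| #1\|}

\begin{document}

\begin{abstract}
We prove that every strongly pseudoconvex CR structure on a compact
three-manifold is a $C^\infty$ limit of CR structures, with the same contact
distribution, that admit CR immersions into $\C^3$. The target can be taken to
be $\C^2$ if and only if the first Chern class vanishes. The proof improves an
approximately holomorphic immersion along a sequence of Heisenberg scales by
inserting small copies of Rossi's example.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

A strongly pseudoconvex real hypersurface in $\C^2$ inherits a contact
distribution, together with a complex structure on that distribution. These data
make sense on an abstract three-manifold, where they are subject to no
integrability condition. The central question of the subject is which of the
abstract Cauchy-Riemann structures are induced by a map to $\C^2$, or at least to
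some $\C^N$.

For embeddings, the answer is that very few are. Rossi \cite{R} found
non-embeddable structures on $S^3$ arbitrarily close to the standard one, and a
generic structure has no non-constant CR functions, even locally \cite{N,JT}.
Nor can embeddability be restored by a perturbation. Near the standard sphere the
embeddable structures form a closed, nowhere dense set \cite{BE,L,B}, and
Epstein \cite{Ep} proved closedness near every embeddable structure. An
overtwisted contact manifold carries no embeddable structure at all \cite{El2}.

In this paper we show that the picture is reversed once the map is allowed to have
self-intersections:
\begin{quotation}
\em After an arbitrarily $C^\infty$-small perturbation, every compact strongly
pseudoconvex CR three-manifold admits a CR immersion into $\C^3$. If its first
Chern class vanishes, it becomes an immersed hypersurface in $\C^2$.
\end{quotation}
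Thus the structures whose \emph{global} CR functions give local coordinates at
every point are dense. The perturbation fixes the contact distribution, which may
be tight or overtwisted, and the given structure need not be close to an
embeddable one. The condition on the Chern class is necessary.

The difficulty is that the result cannot be seen by linearizing. Moving an
immersed hypersurface changes its CR structure only by one of Kuranishi's
``wiggles'', and the wiggles have infinite codimension among all deformations. We
supply the missing directions by cutting small holes in a complex collar of the
manifold and placing a copy of Rossi's example around each hole. Rossi's example
is not embeddable, but it is immersed, and a Runge theorem carries the immersion
past the holes. In this way an almost holomorphic immersion on a layer at distance
$h$ from the manifold yields one at distance $5h$ with half the error, when errors
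are measured in norms adapted to the Heisenberg dilations. The smallness required
is independent of $h$. At very small scales it amounts to a $C^0$ condition on the
CR structure, and this is why the result is global.

The paper is organized as follows. Section~\ref{sec:CR} reviews deformation
tensors. In Section~\ref{sec:runge} we prove the Runge theorem that we need, and
derive from it a gluing lemma whose constants do not depend on the size of the maps
being glued. Section~\ref{sec:rossi} shows that copies of Rossi's example generate
all local deformations to first order. In Section~\ref{sec:contact} we construct
one immersion for each contact structure. Section~\ref{sec:density} contains the
main results and the iteration that proves them.

The closest earlier work is the local deformation theory of Cheng and Lee
\cite{CL}, Bland \cite{B}, and Bland and Duchamp \cite{BD}. In \cite{BD}, a small
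deformation of an embeddable structure is reduced to the sum of a wiggle and a
harmonic tensor. On the sphere, embeddability is a closed linear condition on such
a normal form \cite{B,CuE}. Our theorem shows that the existence of an immersion
imposes no closed condition on it. Particular non-embeddable structures with many
CR functions were constructed by Rossi and by Falbel \cite{Fa}. Herrmann, Hsiao and
Lamel \cite{HHL} proved a density theorem of a different kind, within the class of
embeddable structures. We claim no novelty for two of our tools.
Section~\ref{sec:contact} is assembled from standard contact topology. Runge
approximation for locally biholomorphic maps was singled out by Forstneri\v{c}
\cite{Fo} as the key to immersing parallelizable Stein manifolds, a problem treated
in the recent preprint \cite{Im}. We need targets other than $\C^2$, so we include
a short proof in dimension two. It combines the comb construction of Alarc\'on and
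Forstneri\v{c} \cite{AF} with the idea, from \cite{OA} and \cite{ADGWX}, of using
thin coordinates to reduce approximation on polydiscs to extension in one variable.

\subsection{Notation}

Throughout, $M$ is a compact connected three-manifold without boundary, and
$H=\ker\eta$ is a cooriented contact distribution on $M$. Points of $\C^2$ are
written $\zeta=(z,w)$, and $B_R$ is the open ball of radius $R$ about the origin.
The open $r$-neighbourhood of a set $S$ is $S(r)$. A map is \emph{\'etale} if it is
holomorphic and locally biholomorphic.

We fix an integer $k\ge3$ and write $\norm{\cdot}_j$ for the H\"older norm
$C^{j,1/2}$. All maps and forms are smooth, whatever norm is used to measure them.
The expression $a\prec b$ means $a\le Cb$, for a constant $C$ that depends only on
$k$ and on the parameters fixed in the statement at hand.

\begin{definition}
A complex surface is \emph{covered by planes} if each of its points has an open
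neighbourhood biholomorphic to $\C^2$.
\end{definition}

The letter $Y$ always denotes a surface that is covered by planes.

\section{CR structures and immersions}
\label{sec:CR}

\subsection{Deformation tensors}
\label{sub:tensors}

Let $\cJ$ be the space of complex structures $J$ on $H$ with $d\eta(X,JX)>0$ for
$X\ne0$, with the $C^\infty$ topology. These are the strongly pseudoconvex CR
structures on $(M,H)$. We say that $J$ \emph{immerses} into a complex manifold if
there is an immersion of $M$ into that manifold whose differential is complex linear
on $(H,J)$.

Given $J,J'\in\cJ$, the $(0,1)$-vectors of $J'$ are the vectors $X-\phi(X)$, with
$X$ of type $(0,1)$ for $J$. Here $\phi:H_{(0,1)}\to H_{(1,0)}$ is the
\emph{deformation tensor}, and $|\phi|<1$; see \cite[Section~2]{BD}. The formula
$d(J,J')=\sup|\phi|$ defines a metric on $\cJ$ that induces the $C^0$ topology. The
tensors $t\phi$, $0\le t\le1$, give a path from $J$ to $J'$.

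We use two standard facts. The first is Gray's theorem: a contact distribution that
is $C^k$-close to $H$ is carried to $H$ by a diffeomorphism that is $C^{k-1}$-close
to the identity. In particular, we may assume that $M$ and $H$ are real analytic,
and then the real analytic structures are dense in $\cJ$. The second is that a real
analytic $J$ is induced by an embedding of $M$ as a hypersurface in an open complex
surface \cite{AnF}.

\subsection{The deformation tensor of an immersion}

By an \emph{immersion} between complex surfaces we mean a local diffeomorphism $F$,
not necessarily holomorphic, for which $\partial F$ is invertible. Its deformation
tensor is the vector valued $(0,1)$-form
\[
   \mu_F=(\partial F)^{-1}\db F .
\]
This is the tensor of the complex structure pulled back by $F$. Hence
$\mu_{G\circ F}=\mu_F$ when $G$ is \'etale. The pulled back structure is integrable,
so $\db\mu_F$ is bilinear in $\mu_F$ and its first derivatives, and
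\begin{equation}
\label{eq:MC}
   \norm{\db\mu_F}_{k-1}\prec\norm{\mu_F}_k^2 .
\end{equation}
If $F=F_1\circ\Theta$, where $\Theta$ is a map between domains in $\C^2$, the chain
rule gives
\begin{equation}
\label{eq:chain}
  (\mu_{F_1}\circ\Theta)\,\bigl(\overline{\partial\Theta}
   -\overline{\db\Theta}\,\mu_F\bigr)=\partial\Theta\,(\mu_F-\mu_\Theta).
\end{equation}
The immersions constructed below are very large, and we never estimate them. We
estimate only their deformation tensors.

\begin{lemma}
\label{lem:straighten}
Fix $r,R>0$. Let $K\subset B_R$ be compact and convex, and let $F:K(r)\to Y$ be an
immersion with $\norm{\mu_F}_k$ sufficiently small in terms of $r$ and $R$. Then
there is an embedding $\gamma:K(2r/3)\to\C^2$ with
$\norm{\gamma-\Id}_{k+1}\prec\norm{\mu_F}_k$, such that $F\circ\gamma^{-1}$ is
defined and \'etale on $K(r/2)$.
\end{lemma}

\begin{proof}
Mollify the distance to $K$ and add a small multiple of $|\zeta|^2$. This gives a
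strictly convex defining function for a domain $D$ with
$K(3r/4)\subset D\Subset K(r)$, with bounds that depend only on $r$ and $R$. For
$\mu_F$ small, this function and $|\zeta|^2$ are strictly plurisubharmonic for the
complex structure pulled back by $F$. Since $k\ge3$, the K\"ahler metric with
potential $|\zeta|^2$ has bounded Ricci curvature. H\"ormander's $L^2$ theorem, with
a fixed multiple of $|\zeta|^2$ as weight, therefore gives $\xi:D\to\C^2$ such that
$\gamma=\Id-\xi$ is holomorphic for the pulled back structure and
$\norm{\xi}_{L^2}\prec\sup|\mu_F|$. The map $\xi$ solves the overdetermined elliptic
system $\db\xi-\partial\xi\,\mu_F=-\mu_F$, and interior Schauder estimates give the
stated bound. A map that is $C^1$-close to the identity on the convex set $K(2r/3)$
is an embedding whose image contains $K(r/2)$.
\end{proof}

\section{Approximation of \'etale maps}
\label{sec:runge}

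In this section we show that an immersion can be continued across a convex set with
only a bounded increase in its deformation tensor.

\subsection{A Runge theorem}

\begin{theorem}
\label{thm:runge}
Let $K\subset L$ be compact convex sets in $\C^2$. Every \'etale map from a
neighbourhood of $K$ to $Y$ is a uniform limit on $K$ of \'etale maps from
neighbourhoods of $L$ to $Y$.
\end{theorem}

The starting point is a local version of this statement. An \'etale map $F$ to $Y$
sends a small ball about any point biholomorphically onto a convex domain in a copy
of $\C^2$ in $Y$. By the theorem of Anders\'en and Lempert \cite{AL}, a
biholomorphism between convex domains in $\C^2$ is a locally uniform limit of
automorphisms. Therefore
\begin{equation}
\label{eq:AL}
\text{near each point, $F$ is a uniform limit of \'etale maps $\C^2\to Y$.}
\end{equation}
The next lemma lets us use several such approximations at once.

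\begin{lemma}
\label{lem:subst}
Let $L$ and $L'$ be compact convex sets with $L$ in the interior of $L'$. Let
$E\subset L'$ be closed, and suppose that $L'\setminus E$ is a finite union of
disjoint relatively open sets $W_j$. Let $\Theta:\C^2\to\C^2$ be \'etale, and let
$F$ be an \'etale map to $Y$ defined near $\Theta(E)$. Assume that for each $j$ there
is a neighbourhood $V_j$ of $\Theta(\overline{W}_j\cap E)$ on which $F$ is a uniform
limit of \'etale maps defined near $V_j\cup\Theta(\overline{W}_j)$. Then
$F\circ\Theta$ is a uniform limit on $E\cap L$ of \'etale maps defined near $L$.
\end{lemma}

\begin{proof}
Let $G_j^\nu$ be the approximating maps. After shrinking $V_j$, we may write
$G_j^\nu=F\circ\gamma_j^\nu$ on $V_j$, with $\gamma_j^\nu\to\Id$. Choose a function
$\chi:L'\to[0,1]$ that vanishes near $E$ and equals $1$ outside a small
neighbourhood of $E$. Define $F^\nu=F\circ\Theta$ on $E$, and on $W_j$ set
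\[
 F^\nu=
 \begin{cases}
  F\circ\bigl(\Theta+\chi\,(\gamma_j^\nu\circ\Theta-\Theta)\bigr)&\text{where }\chi<1,\\
  G_j^\nu\circ\Theta&\text{where }\chi=1.
 \end{cases}
\]
These maps are smooth. They converge smoothly to $F\circ\Theta$ near the closure of
$\{\chi<1\}$, and they are \'etale elsewhere. Hence $\mu_{F^\nu}\to0$ on $L'$, and
Lemma~\ref{lem:straighten} completes the proof.
\end{proof}

We apply the lemma twice, each time with a map $\Theta$ built from the entire
function
\[
   \Ein(x)=\int_0^x\frac{1-e^{-s}}{s}\,ds .
\]
Note that $\Ein(x)-\log^+|x|$ is bounded on $\{|x|\le1\}\cup[1,\infty)$.

\begin{lemma}
\label{lem:bidisc}
Let $F$ be an \'etale map to $Y$ defined near the closed unit bidisc, and let
$r<1<R$. Then $F$ is a uniform limit on $\{|z|\le r,\ |w|\le r\}$ of \'etale maps
defined near $L=\{|z|\le R,\ |w|\le r\}$.
\end{lemma}

\begin{proof}
Let $L'=\{|z|\le R+1,\ |w|\le r'\}$, where $r<r'<1$. For a large integer $N$, put
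\[
  v=w+z^N,\qquad \lambda=-\tfrac1N\Ein(v^N),\qquad
  \Theta(z,w)=\bigl(ze^{\lambda/N},\,ve^{\lambda}\bigr).
\]
In the coordinates $(z,v)$ this map is triangular, and
$\partial_v(ve^\lambda)=\exp(\lambda-v^N)$. Thus $\Theta$ is \'etale. Let
$E\subset L'$ be the set where $|v|\le1$ or $v^N\in[1,\infty)$. For large $N$ it
contains $\{|z|\le r,\ |w|\le r\}$, where $\Theta\to\Id$ as $N\to\infty$. On $E$ we
have $\lambda=-\log^+|v|+O(1/N)$ and $|z|^N\le2\max(1,|v|)$. Hence $\Theta(E)$ lies
within $O(1/N)$ of the closed unit bidisc.

At a point of $L'\setminus E$, we have $|v|>1$, the point $v$ lies in one of $N$
sectors of angle $2\pi/N$, and $z=v^{1/N}(1-w/v)^{1/N}$ for one of $N$ branches of
$v^{1/N}$. These choices divide $L'\setminus E$ into relatively open sets $W_j$.
Because $|w/v|\le r'$, the factor $(1-w/v)^{1/N}$ is $1+O(1/N)$. It follows that
$\Theta(\overline{W}_j\cap E)$ has diameter $O(1/N)$. By \eqref{eq:AL} and
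compactness of the bidisc, Lemma~\ref{lem:subst} applies for all large $N$.
\end{proof}

Let $\varpi(z,w)=(\min(\Re z,0)+i\Im z,\,w)$ be the projection onto the half-space
$\{\Re z\le0\}$.

\begin{lemma}
\label{lem:cap}
Theorem~\ref{thm:runge} holds if $K=L\cap\{\Re z\le0\}$ and $\varpi(L)=K$.
\end{lemma}

\begin{proof}
Suppose that $F$ is \'etale on $K(3\delta)$, and let $L'$ be the closure of
$L(\delta)$. The map
\[
   \Theta(z,w)=\bigl(z-\tfrac1N\Ein(e^{Nz}),\,w\bigr)
\]
has Jacobian $\exp(-e^{Nz})$, so it is \'etale. Let $E\subset L'$ be the set where
$\Re z\le0$ or $\Im z\in(2\pi/N)\Z$. Then $\Theta=\varpi+O(1/N)$ on $E$.

Let $W_j$ be the part of $L'$ where $\Re z>0$ and $2\pi j<N\Im z<2\pi(j+1)$. The
projection $K_j$ of $\overline{W}_j$ to the $w$-axis is compact and convex. The set
$\Theta(\overline{W}_j\cap E)$ lies in $\Delta_j\times K_j$, where $\Delta_j$ is a
closed disc of radius $O(1/N)$ about $2\pi ij/N$. For large $N$ we have
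$\Delta_j\times K_j\subset K(2\delta)$. On the other hand,
$\Theta(\overline{W}_j)$ is a compact subset of $\C\times K_j$. After an affine change
in $z$ and a Riemann map in $w$, Lemma~\ref{lem:bidisc} provides the approximations
required by Lemma~\ref{lem:subst}. Finally, $F\circ\Theta\to F$ on $K$ as
$N\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:runge}]
Choose a smooth, strictly convex body $K_0$ in the domain of the map, with $K$ in its
interior. Some parallel body of $K_0$ contains $L$. Given $\delta>0$, a partition of
unity subdivides the family of parallel bodies into a finite sequence
$K_0\subset K_1\subset\dots\subset K_m$ of smooth convex bodies, with $L\subset K_m$,
such that each $K_{j+1}\setminus K_j$ has diameter less than $\delta$. If the steps
are small enough, the principal curvatures lie between positive bounds that are
independent of $\delta$.

Each difference is then contained in a cap of $K_{j+1}$ of depth $O(\delta)$. For
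small $\delta$, this cap misses $K$ and projects orthogonally into its base. What
remains of $K_{j+1}$ when the cap is removed lies in $K_j$. By Lemma~\ref{lem:cap},
a map that is \'etale near $K_j$ can be approximated on $K$ by maps that are \'etale
near $K_{j+1}$. The theorem follows by induction.
\end{proof}

\subsection{Gluing immersions}

\begin{lemma}
\label{lem:glue}
For each $r\in(0,1)$ there is $\e_r>0$ with the following property. Let
$\Pi\subset B_2$ be compact and convex. Let $F:\Pi(r)\to Y$ be an immersion, and let
$\Theta$ be a bounded immersion of an open set $\Omega\supset\Pi(r)$ into $\C^2$.
Suppose that on $\Pi(r)$
\[
   \norm{\Theta-\Id}_{k+1}\le\e_r,\qquad \norm{\mu_F-\mu_\Theta}_k\le\beta,
   \qquad\text{where } 0<\beta\le\e_r .
\]
Then there is an immersion $F':\Omega\to Y$, with relatively compact image, such that
$F'=F$ on $\Pi(r/4)$ and $\norm{\mu_{F'}-\mu_\Theta}_k\prec\beta$ on $\Omega$. The
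constant depends only on $k$ and $r$.
\end{lemma}

\begin{proof}
By \eqref{eq:chain}, the tensor of $F\circ\Theta^{-1}$ has norm $\prec\beta$ on
$\Pi(0.9r)$. Lemma~\ref{lem:straighten} gives a map $\gamma$ with
$\norm{\gamma-\Id}_{k+1}\prec\beta$, such that
$\hat F=F\circ\Theta^{-1}\circ\gamma^{-1}$ is \'etale on $\Pi(0.45r)$. By
Theorem~\ref{thm:runge}, we can approximate $\hat F$ on $\Pi(0.44r)$ by an \'etale map
$G$, defined near a ball that contains the $1$-neighbourhood of $\Theta(\Omega)$. Then
$\hat F=G\circ\gamma'$ on $\Pi(0.43r)$, with $\gamma'$ as close to the identity as we
please. Hence $F=G\circ\Theta'$ on $\Pi(0.4r)$, where
$\Theta'=\gamma'\circ\gamma\circ\Theta$ satisfies
$\norm{\Theta'-\Theta}_{k+1}\prec\beta$. Take a cutoff function $\chi$ that is supported
in $\Pi(r/3)$ and equals $1$ on $\Pi(r/4)$, and put
\[
    F'=G\circ\bigl(\Theta+\chi\,(\Theta'-\Theta)\bigr).
\]
The factor $G$ does not affect the deformation tensor, so the estimate follows.
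\end{proof}

\section{Deformations generated by Rossi's example}
\label{sec:rossi}

By \eqref{eq:MC}, the tensor of an immersion is $\db$-closed to first order. The main
result of this section (Proposition~\ref{prop:model}) says that a small form which
fails to be closed on a set $\Sigma$ is still, to first order, the tensor of an
immersion defined away from $\Sigma$.

\subsection{Rossi's example}

Let $Q_t=\{(x,y,q)\in\C^3: xy-q^2=t\}$. The formula
\[
  R_t(z,w)=\Bigl(z^2+\frac{t\bar w^2}{|\zeta|^4},\;
   w^2+\frac{t\bar z^2}{|\zeta|^4},\; zw-\frac{t\bar z\bar w}{|\zeta|^4}\Bigr)
\]
defines a map $\C^2\setminus\{0\}\to Q_t$. On any compact set it is an immersion for
small $t$, and its tensor depends smoothly on $t$. Where $z\ne0$, we may use
$(\sqrt x,\,q/\sqrt x)$ as local coordinates on $Q_t$. With $f=\bar w/|\zeta|^2$, the
map $R_t$ becomes
\begin{equation}
\label{eq:Rt}
  (z,w)+t\Bigl(\frac{f^2}{2z},\;\frac{wf^2}{2z^2}-\frac{f}{z^2}\Bigr)+O(t^2).
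\end{equation}
Let $\omega=(\bar z\,d\bar w-\bar w\,d\bar z)/|\zeta|^4$ be the Bochner--Martinelli
form. Since $\db f=z\omega$, we find that $\mu_{R_t}=t\sigma+O(t^2)$, where
\begin{equation}
\label{eq:sigma}
  \sigma=\frac{\omega}{|\zeta|^2}\otimes(\bar w\,\partial_z-\bar z\,\partial_w)
  =\frac12\Bigl(\frac{\partial\omega}{\partial z}\otimes\partial_w
        -\frac{\partial\omega}{\partial w}\otimes\partial_z\Bigr).
\end{equation}

The form $\sigma$ involves derivatives of $\omega$. To recover $\omega$ itself, we use
three coordinate systems:
\[
  \kappa_0=\Id,\qquad \kappa_1=(z,\,w+bzw),\qquad \kappa_2=(z,\,w+bw^2).
\]
Here $b>0$ is fixed so small that these maps and their inverses are defined,
injective and close to the identity on the bidisc of radius $7$. We call the forms
$\kappa_j^*\sigma$ and their translates \emph{Rossi forms}.

\begin{lemma}
\label{lem:monopole}
On the punctured bidisc of radius $6$, each of $\omega\otimes\partial_z$ and
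$\omega\otimes\partial_w$ is the sum of a $\db$-exact form and a linear combination of
the three forms $\kappa_j^*\sigma$.
\end{lemma}

\begin{proof}
For a closed vector valued $(0,1)$-form $\phi$ on the punctured bidisc, and a germ of a
holomorphic one-form $\alpha$ at the origin, let $\Res(\phi,\alpha)$ be the integral of
$\alpha(\phi)\wedge dz\wedge dw$ over a small sphere. We normalize it so that
$\Res(\omega\otimes v,\alpha)=\alpha_0(v)$ for constant vectors $v$. In the cover by
$\{z\ne0\}$ and $\{w\ne0\}$, the class of $\phi$ is represented by a Laurent series. The
residues give the coefficients of the terms that are negative in both variables. Thus
$\phi$ is exact if all its residues vanish.

By \eqref{eq:sigma}, $\Res(\sigma,\alpha)\,dz\wedge dw=-\frac12d\alpha$ at the origin. If
$D_j$ is the Jacobian of $\kappa_j$, then $D_j(0)=1$, and a change of variables gives
\[
  \Res(\kappa_j^*\sigma,\alpha)\,dz\wedge dw=-\tfrac12\,d(\alpha/D_j)
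   =-\tfrac12\,d\alpha+\tfrac12\,dD_j\wedge\alpha
\]
at the origin. Now $dD_1=b\,dz$ and $dD_2=2b\,dw$. Hence $\kappa_1^*\sigma-\sigma$ has the
same residues as $\frac b2\,\omega\otimes\partial_w$, and $\kappa_2^*\sigma-\sigma$ has
the same residues as $-b\,\omega\otimes\partial_z$.
\end{proof}

The next lemma adapts Loeb's explicit immersion of the affine quadric into $\C^2$ (see
\cite{Fo}).

\begin{lemma}
\label{lem:rossi}
Fix $s>0$ and $j\in\{0,1,2\}$. For small $t\ne0$, there is an immersion $\Psi_t$ of a
neighbourhood of $\{s\le|\zeta|\le5\}$ into $\C^2$ such that, in the norm
$\norm{\cdot}_{k+2}$,
\[
   \mu_{\Psi_t}=t\,\kappa_j^*\sigma+O(t^2),
   \qquad\text{and}\qquad \Psi_t=\Id+O(t)\quad\text{where }\Re z\le-s .
\]
\end{lemma}

\begin{proof}
Choose $q_0$ with $q_0^2=-t$. Given polynomials $p_1,p_2$ with $p_2(0)=1$, define on $Q_t$
\[
   g=q_0+\frac1x\int_{q_0}^{q}\exp\bigl(p_1(x)+i\pi\,p_2(x)\,q'/q_0\bigr)\,dq' .
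\]
The function $x$ has no critical points on $Q_t$. Its zero set consists of the two lines
$x=0$, $q=\pm q_0$, and the integral vanishes on both. So $g$ is holomorphic. The vector
field $V=x\partial_q+2q\partial_y$ is tangent to $Q_t$, and
\[
   Vx=0,\qquad Vg=\exp\bigl(p_1(x)+i\pi p_2(x)q/q_0\bigr)\ne0 .
\]
Thus $(x,g):Q_t\to\C^2$ is \'etale. So is $\Lambda=(p_3(x),\,e^{p_4(x)}g)$, for any entire
functions $p_3,p_4$ such that $p_3'$ has no zeros.

The map $\kappa_j$ preserves $z$. On the part of the shell where $\Re z\le-s$, the first
component of $R_t\circ\kappa_j$ therefore stays in a compact subset of
$\C\setminus(-\infty,0]$. Near that subset, Runge's theorem lets us make $p_1$, $p_2$,
$p_3$ and $e^{p_4}$ as close as we like to $\log x$, $0$, $\sqrt x$ and $1/\sqrt x$. Here
$\Re\sqrt x<0$, and $p_3$ is taken to be a primitive of the exponential of a polynomial.
Then $\Lambda$ approximates the coordinates $(\sqrt x,\,q/\sqrt x)$. Finally, use
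Theorem~\ref{thm:runge} to approximate $\kappa_j^{-1}$ on the bidisc of radius $6$ by an
\'etale map $G$ on a sufficiently large ball, and put
$\Psi_t=G\circ\Lambda\circ R_t\circ\kappa_j$. The assertions follow from \eqref{eq:Rt} and
\eqref{eq:sigma}.
\end{proof}

\subsection{Superposition}

Convolution with a constant multiple of $\omega$ defines an operator $\cK$ on compactly
supported, vector valued $(0,2)$-forms, with $\db\cK N=N$. The coefficients of $\omega$
are first derivatives of the Newton kernel, so $\cK$ gains one derivative in H\"older
norms.

\begin{proposition}
\label{prop:model}
Given $r\in(0,\frac1{10})$ and $\delta>0$, there are constants $A,\e_1>0$ with the
following property. Let $\Sigma\subset B_3$ be disjoint from the slab $\{|\Re z|\le4r\}$.
Let $\phi$ be a vector valued $(0,1)$-form on $B_3$, and suppose that for some
$\e\in(0,\e_1]$
\[
  \db\phi=N+n,\qquad \supp N\subset\Sigma,\qquad \norm{\phi}_k+\norm{N}_{k-1}\le\e .
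\]
Then there is a bounded immersion $\Theta$ of
\[
   \Omega=\{\zeta\in B_1:\ \Re z>-r,\ \dist(\zeta,\Sigma)>r\}
\]
into $\C^2$ such that $\norm{\Theta-\Id}_{k+1}\le A\e$ on $\Omega\cap\{\Re z<r\}$, and
\[
   \norm{\mu_\Theta-\phi}_k\le C\norm{n}_{k-1}+\delta\e\qquad\text{on }\Omega .
\]
The constant $C$ depends only on $k$.
\end{proposition}

\begin{proof}
In this proof, the constants in $O(\cdot)$ may depend on $r$ and $\delta$.

We first approximate $\phi$ by a sum of Rossi forms. Let $\chi$ be supported in $B_3$ and
equal to $1$ on $B_2$, and let $N^+$ be the part of $\chi N$ supported in $\{\Re z>0\}$.
The form $\phi-\cK N^+-\cK(\chi n)$ is closed on the convex set $B_2\cap\{\Re z>-4r\}$.
Hence on $D=B_{3/2}\cap\{\Re z>-2r\}$ we have
\[
  \phi=\cK N^++\cK(\chi n)+\db\xi',\qquad \norm{\xi'}_{k+1}=O(\e),\qquad
  \norm{\cK(\chi n)}_k\le C\norm{n}_{k-1}.
\]
Partition $B_3$ into cells of small diameter, choose a point $p$ in each, and let $v_p$ be
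the suitably normalized integral of $N^+$ over the cell. The kernel $\omega$ is smooth away
from the origin. So if the cells are small in terms of $r$ and $\delta$, the Riemann sum
$\sum_p\omega(\,\cdot-p)\otimes v_p$ is within $\delta\e/4$ of $\cK N^+$ on $\Omega$.

Apply Lemma~\ref{lem:monopole} to each term, and cut off the resulting primitive in the
ball of radius $r/4$ about $p$. Then move the poles of the Rossi forms slightly, so that
$\Re z$ takes distinct values at them. We obtain a form
\[
  \phi'=\sum_{i=1}^m t_i\sigma_i+\db\xi\quad\text{on }D,\qquad
  |t_i|+\norm{\xi}_{k+1}=O(\e),
\]
with $\norm{\phi-\phi'}_k\le C\norm{n}_{k-1}+\delta\e/2$ on $\Omega$. The Rossi forms
$\sigma_i$ and their poles $p_i$ depend only on $r$ and $\delta$. The poles lie in
$\{\Re z>3r\}$, and $t_i=0$ unless $\dist(p_i,\Sigma)<r/2$.

We now pass the poles one at a time. Number them, and choose constants $c_i$, so that
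\[
   2r=c_0<\Re z(p_1)<c_1<\dots<\Re z(p_m)<c_m,\qquad c_m>2 .
\]
Choose $s<r/4$ so that each pole is at distance more than $4s$ from all the hyperplanes
$\{\Re z=c_i\}$. Let $S_i=D\cap\{c_{i-1}-s<\Re z<c_i+s\}$ for $i\ge1$, and let
$S_0=D\cap\{\Re z<c_0+s\}$. The forms $\sigma_j$ with $j\ne i$ are exact on a convex
neighbourhood of $\overline{S}_i$. So $\phi'=t_i\sigma_i+\db\xi_i$ on $S_i$, with
$\norm{\xi_i}_{k+1}=O(\e)$; for $i=0$ the first term is absent.

If $i=0$ or $t_i=0$, put $\Theta_i=\Id+\xi_i$ on $S_i$. Otherwise translate the map of
Lemma~\ref{lem:rossi} to $p_i$, and put $\Theta_i=\Psi_{t_i}\circ(\Id+\xi_i)$ on the part
of $S_i$ where $|\zeta-p_i|>2s$. In both cases \eqref{eq:chain} gives
\[
   \norm{\mu_{\Theta_i}-\phi'}_k=O(\e^2).
\]
For $i\ge1$, we also have $\norm{\Theta_i-\Id}_{k+1}=O(\e)$ where $|\Re z-c_{i-1}|<s$.

Set $\Theta_0'=\Theta_0$. Given $\Theta_{i-1}'$, apply Lemma~\ref{lem:glue} with radius $s$
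to $F=\Theta'_{i-1}$, $\Theta=\Theta_i$ and $\Pi=\overline{B}_1\cap\{\Re z=c_{i-1}\}$,
stopping when $\Pi$ is empty. This gives an immersion $\Theta_i'$ on the domain of
$\Theta_i$ that agrees with $\Theta_{i-1}'$ near $\Pi$ and has tensor $\phi'+O(\e^2)$.
Inside $B_1$ the maps $\Theta_i'$ fit together along the hyperplanes, and they define
$\Theta$ on $\Omega$. For $\e_1$ small, the error $O(\e^2)$ is at most $\delta\e/2$.
\end{proof}

We also need to move the support of $\db\phi$ into a prescribed small set.

\begin{lemma}
\label{lem:push}
Let $B'\subset B_1$ be a ball and let $\delta>0$. There is a constant $A$ such that every
vector valued $(0,2)$-form $N_0$ supported in $B_1$ can be written as $N_0=\db\psi+N+n$,
with $\psi$ and $n$ supported in $B_2$, with $N$ supported in $B'$, and with
\[
  \norm{\psi}_k+\norm{N}_{k-1}\le A\norm{N_0}_{k-1},\qquad
  \norm{n}_{k-1}\le\delta\norm{N_0}_{k-1}.
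\]
\end{lemma}

\begin{proof}
A distribution on $B_2$ that annihilates all the forms $\db\psi+N$ is holomorphic and
vanishes on $B'$, so it is zero. By the Hahn--Banach theorem, these forms are dense among
the test forms on $B_2$.

Let $\chi$ be supported in $B_2$ and equal to $1$ on $B_{3/2}$. Then
$N_0=\db(\chi\cK N_0)-\db\chi\wedge\cK N_0$. As $N_0$ ranges over the unit ball of
$\norm{\cdot}_{k-1}$, the last term is bounded in every $C^j$ norm, so it ranges over a
precompact set. Finitely many forms $\db\psi+N$ therefore approximate all its values to
within $\delta$.
\end{proof}

\section{Immersions inducing a given contact structure}
\label{sec:contact}

The iteration in Section~\ref{sec:density} needs one immersion from which to start. We
obtain it by attaching handles to an immersed overtwisted sphere.

\subsection{Cobordisms from an overtwisted sphere}

In the coordinates $(\log|z|,\log|w|)$, the unit sphere is a strictly convex curve. Insert
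a small loop in this curve, keeping the curvature non-zero. The torus invariant immersed
sphere over the new curve is strongly pseudoconvex. Its contact form is
$a\,d\arg z+b\,d\arg w$, where $(a,b)$ is normal to the curve, and this normal now makes an
extra full turn. The induced contact structure $H_0$ on $S^3$ is thus a full Lutz twist of
the standard one, and it is overtwisted.

\begin{lemma}
\label{lem:cobordism}
There is a Weinstein cobordism $W$ from $(S^3,H_0)$ to $(M,H)$. If $c_1(H)=0$, we can choose
$W$ with only $2$-handles and with $c_1(W)=0$.
\end{lemma}

\begin{proof}
Etnyre and Honda \cite{EH} proved that an overtwisted contact three-manifold is Stein
cobordant to every contact three-manifold. This gives the first statement. Now suppose that
$c_1(H)=0$.

Perform contact $(+1)$-surgery on a Legendrian unknot in a Darboux ball of $M$, with
Thurston--Bennequin number $-3$ and rotation number $0$. The knot is stabilized, so the
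result $(M',H')$ is overtwisted. The surgery is undone by a Weinstein cobordism $W_1$ from
$M'=M\#\mathbb{RP}^3$ to $M$, with a single $2$-handle. We have $H^2(W_1)=H^2(M)\oplus\Z$,
and the components of $c_1(W_1)$ are $c_1(H)$ and, up to sign, the rotation number. Thus
$c_1(W_1)=0$, and hence $c_1(H')=0$.

A trivialization of $H'$ gives a spin structure on $M'$. By \cite{Ka}, $M'$ is surgery on an
evenly framed link in $S^3$ such that this spin structure extends over the trace $W_2$.
Since $H_0$ is overtwisted, we can make the link Legendrian, in the complement of an
overtwisted disc, with rotation numbers zero and with any odd Thurston--Bennequin numbers. So
$W_2$ becomes a Weinstein cobordism with $c_1(W_2)=0$, ending at an overtwisted structure
$H''$ on $M'$. As $W_2$ is simply connected, its spin$^c$ structure comes from its spin
structure. Therefore $H''$ and $H'$ define the same spin$^c$ structure.

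By \cite{Go}, the only remaining obstruction to a homotopy between $H''$ and $H'$ is the
integer $d_3(H'')-d_3(H')$, and
\[
   d_3(H'')=d_3(H_0)-\tfrac14\bigl(2\chi(W_2)+3\operatorname{sign}(W_2)\bigr).
\]
Adding a split $0$-framed Hopf link changes this number by $-1$. Adding a split link of $22$
components that describes the K3 surface changes it by $+1$. Both links are evenly framed,
and neither changes $M'$ or its spin structure. So we may assume that $H''$ is homotopic to
$H'$, and hence isotopic to it \cite{El1}.

Let $W=W_2\cup W_1$. The restriction $H^1(W_1)\to H^1(M')$ is onto, so $H^2(W)$ injects into
$H^2(W_2)\oplus H^2(W_1)$. Thus $c_1(W)=0$.
\end{proof}

\subsection{A target for all Chern classes}
\label{sub:target}

Blow up $\PP^2$ at a point, and let $Y_1$ be the complement of the strict transform of a
smooth conic through that point. The strict transform is an ample section of the ruling, of
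self-intersection $3$. Hence $Y_1$ is affine, and it is an affine line bundle over $\PP^1$.
The complement of any fibre is $\C^2$, so $Y_1$ is covered by planes. It is homotopy
equivalent to a sphere of self-intersection $-3$, on which $c_1(Y_1)$ takes the value $-1$.
Like every Stein surface, $Y_1$ admits a holomorphic immersion into $\C^3$ \cite{GE}.

\begin{proposition}
\label{prop:start}
Some $J\in\cJ$ immerses into $Y_1$. If $c_1(H)=0$, then some $J\in\cJ$ immerses into $\C^2$.
\end{proposition}

\begin{proof}
Let $Y$ be $Y_1$ or $\C^2$ accordingly, and give the cobordism $W$ of
Lemma~\ref{lem:cobordism} its almost complex structure. The immersion of $(S^3,H_0)$ into
$\C^2\subset Y$ extends to a collar. We extend its differential over the handles to a complex
bundle map $TW\to TY$ that is an isomorphism on fibres. There is an integer obstruction for
each $2$-handle. For $Y=\C^2$, these integers represent $c_1(W)$ and vanish. For $Y=Y_1$, we
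cancel them by changing the map on each core by an element of $\pi_2(Y_1)$.

All handles have index at most $2$. By the Smale--Hirsch theorem, the bundle map is homotopic,
relative to the collar, to the differential of a local diffeomorphism $W\to Y$. Pull back the
complex structure of $Y$. We now apply Eliashberg's ambient existence theorem
\cite[Theorem~13.4]{CE}. It concerns a complex structure on a Weinstein cobordism that induces
the Weinstein structure near the lower boundary and is homotopic, relative to that boundary, to
a compatible almost complex structure. It states that the cobordism can then be shrunk, by an
isotopy fixed near the lower boundary, to a Stein cobordism in the given Weinstein homotopy
class. The upper boundary of the shrunken cobordism is strongly pseudoconvex, is contactomorphic
to $(M,H)$, and is immersed in $Y$.
\end{proof}

\section{Density of immersed CR structures}
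\label{sec:density}

\subsection{Statement of the Density Theorem}

\begin{theorem}
\label{thm:main}
Let $(M,H)$ be a compact cooriented contact three-manifold, and let $\cJ$ be its space of
strongly pseudoconvex CR structures, with the $C^\infty$ topology.
\begin{enumerate}
\item[(a)] The structures that immerse into $\C^3$ are dense in $\cJ$.
\item[(b)] If $c_1(H)=0$ in $H^2(M,\Z)$, then the structures that immerse into $\C^2$ are
dense in $\cJ$. If $c_1(H)\ne0$, there are none.
\end{enumerate}
\end{theorem}

An immersion into $\C^2$ trivializes the complex bundle $H\oplus\C$, which proves the last
assertion. The rest follows from Section~\ref{sub:target} and the next theorem.

\begin{theorem}
\label{thm:dichotomy}
Let $Y$ be a complex surface covered by planes. The set of structures in $\cJ$ that immerse
into $Y$ is either empty or dense.
\end{theorem}

\begin{corollary}
\begin{enumerate}
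\item[(a)] If $c_1(H)=0$, then the structures that are induced by an immersion into a real
algebraic hypersurface of $\C^2$ are dense in $\cJ$.
\item[(b)] Every structure near the standard one on $S^3$ is a limit of structures that immerse
into $\C^2$ but embed into no $\C^N$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (a), use Nash's theorem to realize $M$ as a smooth component of a real algebraic set.
Approximate the immersion by a polynomial map, and apply Gray's theorem. For (b), the
non-embeddable structures are open and dense near the standard one \cite{BE,L,B}.
\end{proof}

\begin{remark}
Theorem~\ref{thm:main} is sharp in three respects. The perturbation cannot be omitted, by
\cite{JT}. Immersions cannot be replaced by embeddings, by \cite{L} or \cite{El2}. By part (b),
the dimension in part (a) cannot be lowered.
\end{remark}

\subsection{Anisotropic norms on a collar}

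Fix a real analytic $J\in\cJ$, and realize $M$ as the zero set of a strictly plurisubharmonic
defining function $\rho$ on a complex surface $U$. For small $h>0$, put
\[
  u=\rho/h,\qquad g_h=i\,\partial u\wedge\db u+i\,\partial\db u,\qquad
  L_h=\{1\le u\le4\}.
\]
From now on, norms and distances on $U$ refer to the Hermitian metric $g_h$. We write
$\norm{\cdot}_{k,h}$ when the scale needs to be shown. A constant is \emph{universal} if it
depends only on $k$, provided that $h$ is small in terms of $k$ and $(U,\rho)$. In the rest of
the paper, the constants in $\prec$ are universal.

At each point $p$ near $M$, there are holomorphic coordinates $(z',w')$ with
\[
  \rho-\rho(p)=\Re z'+|w'|^2+O(|z'|^2+|z'||w'|+|w'|^3),
\]
uniformly in $p$. In the dilated coordinates $Z=z'/h$, $W=w'/\sqrt h$, we have
\begin{equation}
\label{eq:model}
   u-u(p)=\Re Z+|W|^2+O(\sqrt h)
\end{equation}
with all derivatives on compact sets. Thus $g_h$ converges to a fixed metric as $h\to0$, and so
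does $g_{5h}$. The norms $\norm{\cdot}_{k,h}$ and $\norm{\cdot}_{k,5h}$ are therefore equivalent
to each other, and locally to the coordinate norms, with universal constants.

The \emph{chart at $p$} is the map $\zeta=a^{-1}(e^{Z/2}-1,\,W)$, restricted so that its image
is $B_4$. Here $a>0$ is a small universal constant. By \eqref{eq:model}, the function
$v_p=e^{u-u(p)}-1$ is close to $|1+az|^2e^{a^2|w|^2}-1$ in this chart. We may therefore arrange
that on $B_4$
\begin{equation}
\label{eq:convex}
  |u-u(p)|<\tfrac14,\qquad \frac{\partial v_p}{\partial\Re z}\ge a,\qquad
  \operatorname{Hess}v_p\ge a^2,\qquad v_p\ge2a\Re z+\tfrac12a^2|\zeta|^2 .
\end{equation}
The transition maps between these charts satisfy universal bounds.

At small scales, these norms see only the $C^0$ distance between CR structures.

\begin{lemma}
\label{lem:initial}
Suppose that $J_0\in\cJ$ immerses into $Y$. Then there is an immersion $F$ of a neighbourhood of
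$M$ in $U$ into $Y$, such that the norm of its tensor on $L_h$ satisfies
\[
   \limsup_{h\to0}\norm{\mu_F}_{k,h}\prec d(J,J_0).
\]
\end{lemma}

\begin{proof}
Let $T$ be the Reeb field of $\eta$. Extend the given immersion to a map $F$ whose differential
along $M$ is complex linear on the complex line spanned by $T$. Along $M$, the form $\mu_F$ then
vanishes on that line, and on $H_{(0,1)}$ it is the deformation tensor of $J_0$. In particular, it
takes values in $H_{(1,0)}$. Hence $\partial\rho\circ\mu_F=\rho\,\alpha$ for a smooth form
$\alpha$, that is, $\partial u\circ\mu_F=u\,\alpha$.

In the coordinates $(Z,W)$ at a point $p\in L_h$, the form $\alpha$ is $O(\sqrt h)$ with all
derivatives. In the same sense,
\[
   dW\circ\mu_F=c\,d\overline W+O(\sqrt h),
\]
where $c$ is a constant with $|c|\le d(J,J_0)+O(h)$. By \eqref{eq:model}, the forms $\partial u$
and $dW$ converge to a fixed $(1,0)$-coframe. The lemma follows.
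\end{proof}

\subsection{Improving an immersion}

The following estimate is the heart of the proof.

\begin{proposition}
\label{prop:improve}
There is a universal $\e_0>0$ such that the following holds for all small $h$ and all
$\e\in(0,\e_0]$. If $F:L_h\to Y$ is an immersion with $\norm{\mu_F}_{k,h}\le\e$, then there is an
immersion $F':L_{5h}\to Y$ with $\norm{\mu_{F'}}_{k,5h}\le\e/2$.
\end{proposition}

\begin{proof}
We exhaust $\{1\le u\le20\}$ by convex caps. We then choose a form $\phi$ that equals $\mu_F$ at the
bottom, vanishes at the top, and is nearly closed near the bases of the caps. Finally, we continue
$F$ across the caps with tensor close to $\phi$. The constants lost in the last step are fixed
before the accuracy of $\phi$ is chosen.

\smallskip
\emph{Step 1: the caps.}
We choose small universal constants $\ell$ and $\tau$, in that order, with $1/\tau$ an integer. Take
a finite set $P\subset\{1\le u\le22\}$ and functions $\chi_p\ge0$, $p\in P$, such that $\chi_p$ is
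supported in the ball $B_\ell$ of the chart at $p$, and $\sum\chi_p=1$ on $\{1\le u\le22\}$. We can
do this so that the derivatives of $\chi_p$, and the number of charts that meet a given chart, are
bounded in terms of $\ell$. Divide $P$ into a bounded number of classes, each consisting of points
whose charts are disjoint.

Starting from $u_0=u$, run through the classes cyclically. At step $j$, obtain $u_{j+1}$ from $u_j$
by subtracting $\tau\chi_p$ for each $p$ in the current class. Put
\[
    A_j=\{1\le u\le22,\ u_j\le2\}.
\]
A full cycle lowers $u_j$ by $\tau$. So $A_0=\{1\le u\le2\}$, and $A_m=\{1\le u\le20\}$ for a
universal integer $m$.

Call $p$ \emph{active} at step $j$ if it belongs to the current class and $\supp\chi_p$ meets
$A_{j+1}\setminus A_j$. The chart at an active point lies in $\{\frac32\le u\le21\}$. If $\tau$ is
small in terms of $\ell$, then in this chart both $e^{u_j-2}-1$ and $e^{u_{j+1}-2}-1$ differ from
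$v_p$ by $O(\ell)$ in $C^2$. By \eqref{eq:convex}, the sets $A_j$ and $A_{j+1}$ are convex in the
chart, and
\[
    A_{j+1}\cap B_4\cap\{\Re z\ge-3\ell\}\subset B_{1/4}.
\]
In the chart, the two sets agree outside $B_\ell$. The \emph{cap} at $p$ is the part of
$A_{j+1}\cap B_4$ where $\Re z\ge-2\ell$. Its base
\[
    \Pi=A_j\cap B_4\cap\{\Re z=-2\ell\}
\]
is compact and convex. The convex set $A_{j+1}\cap B_4$ contains a point of $B_\ell$, and hence also
a point with $\Re z=-3\ell$. It follows that
\begin{equation}
\label{eq:transverse}
   \dist(\zeta,\Pi)\prec\dist(\zeta,A_{j+1})+|\Re z+2\ell|\qquad\text{for }\zeta\in B_1 .
\end{equation}

\smallskip
\emph{Step 2: the form $\phi$.}
Let $\theta$ be a function of $u$ that equals $1$ for $u\le3$ and $0$ for $u\ge\frac72$. Let $P'$ be
the set of $p\in P$ for which $\chi_p\db\theta\ne0$. Their charts lie in $\{\frac52\le u\le4\}$.

Consider the hyperplanes $\{\Re z=-2\ell\}$ in the charts at all points of $P$. Only boundedly many of
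them meet a given chart, so their $s$-neighbourhoods occupy volume $O(s)$ in it. For each $p\in P'$ we
can therefore choose a ball $B^p\subset B_1$ in the chart at $p$, from a universal finite list, whose
distance from all these hyperplanes has a universal positive lower bound. Let $\Sigma$ be the union of
the balls $B^p$. Let $\Sigma^+\subset\{u<5\}$ be a closed neighbourhood of $\Sigma$, of universal
radius, that still keeps a universal distance from the hyperplanes. Choose a universal $r>0$ such that,
in the ball $B_{7/2}$ of each chart, $\Sigma$ misses the slab $\{|\Re z+2\ell|\le4r\}$ and the
coordinate $r$-neighbourhood of $\Sigma$ lies in $\Sigma^+$.

Now let $\delta>0$, and assume $\e\le\delta$. By Lemma~\ref{lem:push}, we can write
\[
  \chi_p\,\db\theta\wedge\mu_F=\db\psi_p+N_p+n_p,\qquad p\in P',
\]
with $N_p$ supported in $B^p$ and $\norm{n_p}_{k-1}\prec\delta\e$. On $\{1\le u\le22\}$, define
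\[
  \phi=\theta\mu_F-\sum\psi_p,\qquad N=\sum N_p,\qquad n=\theta\,\db\mu_F+\sum n_p .
\]
Then $\phi=\mu_F$ for $u\le\frac52$, and $\phi=0$ for $u\ge4$. Using \eqref{eq:MC}, we obtain
\begin{equation}
\label{eq:phi}
  \db\phi=N+n,\quad \supp N\subset\Sigma,\quad \norm{n}_{k-1}\prec\delta\e,\quad
  \norm{\phi}_k+\norm{N}_{k-1}\le A_\delta\,\e ,
\end{equation}
where $A_\delta$ depends only on $k$ and $\delta$. We take $A_\delta$ large enough that the last bound
also holds for the coordinate norms in each chart.

\smallskip
\emph{Step 3: continuation.}
We claim that there are universal constants $r_j,C_j>0$ with the following property. If $\e$ is small in
terms of $k$ and $\delta$, then for $0\le j\le m$ there is an immersion
\[
  F_j:\bigl(A_j(r_j)\cap\{u\ge1\}\bigr)\setminus\Sigma^+\to Y
  \qquad\text{with}\qquad \norm{\mu_{F_j}-\phi}_k\le C_j\delta\e .
\]
For $j=0$, take $F_0=F$.

Suppose that $F_j$ has been constructed, and let $p$ be active at step $j$. Translate the chart at $p$ so
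that the base $\Pi$ lies in $\{\Re z=0\}$. By \eqref{eq:phi}, we may apply Proposition~\ref{prop:model}
with $A_\delta\e$ in place of $\e$ and $\delta/A_\delta$ in place of $\delta$. It gives a bounded
immersion $\Theta$ of the set $\Omega$, with
\[
   \norm{\mu_\Theta-\phi}_k\prec\delta\e .
\]
Near $\Pi$, the map $\Theta$ is as close to the identity as required, because $\e$ is small. Both $F_j$
and $\Theta$ are defined on a neighbourhood of $\Pi$ of universal radius, and there
$\norm{\mu_{F_j}-\mu_\Theta}_k\prec\delta\e$. Lemma~\ref{lem:glue} now gives an immersion
$F^p:\Omega\to Y$ with $\norm{\mu_{F^p}-\phi}_k\prec\delta\e$, which agrees with $F_j$ on a neighbourhood
of $\Pi$ of universal radius.

Define $F_{j+1}$ to be $F^p$ on the side $\Re z\ge0$ of the base, near the cap at each active point $p$,
and to be $F_j$ elsewhere. The set $A_{j+1}\setminus A_j$ lies in the caps, at a universal distance from
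their bases. So $F_{j+1}$ is defined on the required set if $r_{j+1}$ is small. By
\eqref{eq:transverse}, the two definitions then agree on a strip of universal width about each base. The
active charts are disjoint, so the estimate holds with a universal constant $C_{j+1}$. This proves the
claim.

\smallskip
The layer $L_{5h}=\{5\le u\le20\}$ lies in $A_m\setminus\Sigma^+$, and $\phi$ vanishes on it. The
restriction $F'$ of $F_m$ therefore satisfies $\norm{\mu_{F'}}_{k,5h}\le C\delta\e$, with $C$ universal.
Choose $\delta=1/(2C)$, and then choose $\e_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dichotomy}]
Let $\cJ_Y$ be the set of structures that immerse into $Y$. We first show that there is $c>0$, depending
only on $k$, with the following property:
\begin{quotation}
\em If $J$ is real analytic and $d(J,J_0)<c$ for some $J_0\in\cJ_Y$, then $J$ is a $C^{k-2}$ limit of
elements of $\cJ_Y$.
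\end{quotation}
Choose $c$ so that Lemma~\ref{lem:initial} gives an immersion whose tensor has norm at most $\e_0$ on the
layers at all sufficiently small scales. Fix a small $h$. For large $\nu$, start at the scale $5^{-\nu}h$
and apply Proposition~\ref{prop:improve} $\nu$ times. The result is an immersion $F^\nu:L_h\to Y$ with
\[
   \norm{\mu_{F^\nu}}_{k,h}\le2^{-\nu}\e_0 .
\]
As $\nu\to\infty$, the CR structures induced by $F^\nu$ on the hypersurface $\{\rho=2h\}$ converge in $C^k$
to the structure induced by $U$. Identify this hypersurface with $M$ by a gradient flow of $\rho$. As
$h\to0$, its CR structure converges smoothly to $(H,J)$. Thus $(H,J)$ is a $C^k$ limit of CR structures on
$M$ that immerse into $Y$. Gray's theorem returns their contact distributions to $H$, at the cost of two
derivatives. This proves the stated property.

Now suppose that $J_0\in\cJ_Y$, and let $J$ be any real analytic structure. By Section~\ref{sub:tensors},
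there are real analytic structures $J_1,\dots,J_l=J$ with $d(J_{i+1},J_i)<c/2$ for $0\le i<l$. If $J_i$ is a
$C^0$ limit of elements of $\cJ_Y$, then $J_{i+1}$ is at distance less than $c$ from one of them, and so it
is a $C^{k-2}$ limit of elements of $\cJ_Y$. By induction, the same is true of $J$. The integer $k$ is
arbitrary, and the real analytic structures are dense, so $\cJ_Y$ is dense in $\cJ$.
\end{proof}

\end{document}
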